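\documentclass[smallextended]{svjour3}
\smartqed
\usepackage{amsmath,amssymb}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\bszero}{\boldsymbol{0}}
\newcommand{\bsone}{\boldsymbol{1}}
\newcommand{\bse}{\boldsymbol{e}}
\newcommand{\bsh}{\boldsymbol{h}}
\newcommand{\bsk}{\boldsymbol{k}}
\newcommand{\bsl}{\boldsymbol{\ell}}
\newcommand{\bsn}{\boldsymbol{n}}
\newcommand{\bsp}{\boldsymbol{p}}
\newcommand{\bst}{\boldsymbol{t}}
\newcommand{\bsv}{\boldsymbol{v}}
\newcommand{\bsx}{\boldsymbol{x}}
\newcommand{\bsz}{\boldsymbol{z}}
\newcommand{\bsxi}{\boldsymbol{\xi}}
\newcommand{\bsgamma}{\boldsymbol{\gamma}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\Rcal}{\mathcal{R}}
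\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\wor}{\mathrm{wor}}
\newcommand{\rkor}{\mathrm{kor}}
\newcommand{\rsob}{\mathrm{sob}}
\newcommand{\rsym}{\mathrm{sym}}
\newcommand{\rsobodda}{\mathrm{sob}(\mathrm{odd}+\alpha)}
\allowdisplaybreaks
\begin{document}

\title{Lattice rules in dimension three beyond Bakhvalov's bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We study quasi-Monte Carlo (QMC) integration over the three-dimensional unit cube by rank-1 lattice rules with $N$ points. Averaging over generating vectors gives rules with Zaremba index of order $N/(\log N)^2$, and Bakhvalov's bound of 1959 on their error. Goda, Suzuki and Yoshiki showed that the error of tent-transformed and symmetrized lattice rules for non-periodic integrands is controlled by the same sums over the dual lattice. We prove that the averaging bounds are not sharp. Every sufficiently large number of points is, up to a constant factor, the size of a rank-1 lattice with Zaremba index at least of order $N/(\log N)^{4/3}$; the conjectured exponent is $1$. For every smoothness $\alpha>1/2$, the exponent of $\log N$ in the worst-case error bound for the Korobov space drops from $2\alpha$ to $(4\alpha+1)/3$. For tent-transformed rules in the non-periodic Sobolev space of second order it drops from $4$ to $10/3$. The lattices are obtained from pairs of rational lines in the plane, by means of Selberg's spectral gap and a bilinear estimate for Kloosterman fractions.
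\end{abstract}

\section{Introduction}
This paper is concerned with the approximation of
\[ I(f)=\int_{[0,1]^s}f(\bsx)\rd\bsx \qquad\text{by}\qquad Q_P(f)=\frac1{|P|}\sum_{\bsx\in P}f(\bsx), \]
where $P\subset[0,1]^s$ is a finite multiset. The quality of such a quasi-Monte Carlo (QMC) rule on a normed space $V$ is measured by its worst-case error
\[ e^{\wor}(P;V):=\sup_{\|f\|_V\le1}|Q_P(f)-I(f)|. \]
We ask how small this error can be when $P$ is a rank-1 lattice point set. General accounts of the subject are \cite{DKP22,Nie92}.

\begin{definition}
For $N\ge2$ and $\bsz\in\{1,\ldots,N-1\}^s$, the rank-1 lattice point set $P_{N,\bsz}$ consists of the points $n\bsz/N \bmod 1$, $0\le n<N$. Its dual lattice is $P^\perp_{N,\bsz}=\{\bsk\in\ZZ^s\mid \bsk\cdot\bsz\equiv0\pmod N\}$. With $r(\bsk)=\prod_j\max(1,|k_j|)$ and $\sigma>1$, we put
\[ \rho(N,\bsz):=\min_{\bszero\ne\bsk\in P^\perp_{N,\bsz}}r(\bsk),\qquad
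S_\sigma(N,\bsz):=\sum_{\bszero\ne\bsk\in P^\perp_{N,\bsz}}r(\bsk)^{-\sigma}. \]
The number $\rho(N,\bsz)$ is called the Zaremba index.
\end{definition}

These two quantities underlie the error analysis of lattice rules. In the Korobov space $\Hcal(K^{\rkor}_{\alpha,\bsgamma,s})$ of periodic functions, with smoothness $\alpha>1/2$ and weights $\bsgamma$, the squared worst-case error is at most a constant times $S_{2\alpha}$, with equality for unit weights. Following work of Hickernell \cite{Hic02} and of Dick, Nuyens and Pillichshammer \cite{DNP14}, Goda, Suzuki and Yoshiki \cite{GSY19} bounded the errors of tent-transformed and symmetrized lattice rules in non-periodic Sobolev spaces by $S_2$ and $S_\alpha$. The Zaremba index also controls lattice-based rules in Besov spaces \cite{DPSUY18}.

The classical existence results \cite{Bak59,Zar74} give generating vectors with
\begin{align}\label{eq:classical}
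\rho(N,\bsz)\gg\frac{N}{(\log N)^{s-1}},\qquad S_\sigma(N,\bsz)\ll\frac{(\log N)^{\sigma(s-1)}}{N^\sigma};
\end{align}
the second bound is Bakhvalov's, for prime $N$. They rest on averaging. There are about $\delta N(\log N)^{s-1}$ vectors with $r(\bsk)\le\delta N$, each lies in the dual lattice with probability about $1/N$, and the argument stops when the expected number reaches one. The resulting error bounds are of larger order than the optimal error $N^{-\alpha}(\log N)^{(s-1)/2}$, which is attained by Frolov's rule \cite{Fro76} and by higher order digital nets \cite{GSY18}.

It has long been conjectured that the exponent $s-1$ in the first bound of \eqref{eq:classical} can be replaced by $s-2$, see \cite{Nie78,Zar72}. For $s=2$, Fibonacci lattices achieve this, and the statement for every $N$ is Zaremba's conjecture on continued fractions. Moshchevitin, Murphy and Shkredov \cite{MMS26} went beyond averaging in that problem, and a proof has been announced in \cite{Shk26,Zha26}. For $s\ge3$ we know of no published improvement of either exponent in \eqref{eq:classical}, even along a sequence of $N$. Badziahin \cite{Bad13} and Fregoli and Kleinbock \cite{FK22} gained almost a full logarithm in the analogous problem for real vectors. However, their vectors do not yield good lattice points by rounding.

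\subsection{Summary of main findings}
We work in dimension $s=3$ and obtain the following results.
\begin{enumerate}
\item In Section~\ref{subsec:main} we prove that, for every $\sigma>1$ and all large $X$, there are $N\asymp X$ and $\bsz$ with
\[ \rho(N,\bsz)\gg\frac{N}{(\log N)^{4/3}},\qquad S_\sigma(N,\bsz)\ll\frac{(\log N)^{(4\sigma+2)/3}}{N^\sigma}. \]
The first bound closes two thirds of the gap between \eqref{eq:classical} and the conjecture. The second improves Bakhvalov's exponent $2\sigma$ for every $\sigma>1$.
\item In Section~\ref{subsec:errors} we deduce improved error bounds for lattice rules in Korobov spaces, and for tent-transformed and symmetrized lattice rules in the non-periodic spaces of \cite{GSY19}.
\end{enumerate}
We do not reach the conjectured exponent $1$. Moreover, $N$ can be prescribed only up to a constant factor, and the proof does not cover $s\ge4$.

The proof views a three-dimensional lattice point set as a pair of rational lines in the plane (Section~\ref{sec:lines}). The conditions on dual vectors with $|k_1|\le|k_2|$ depend essentially on the first line and the crossing point, and the other conditions on the second line and the crossing point. Each line therefore carries a thin set of admissible points (Section~\ref{subsec:weights}). Although these sets have very small measure, together they cover the torus almost evenly (Section~\ref{subsec:flat}), so that many pairs of lines cross at a point admissible for both. This leaves only the dual vectors with small $k_1$ and $k_2$, which are handled by a bilinear estimate.

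Three ideas come from earlier work. The construction of the admissible sets follows the local lemma method of Peres and Schlag \cite{PS10} and the lattice point counting of \cite{Bad13,FK22}. Joining two one-sided constructions by a spectral gap is the strategy of \cite{MMS26} for $s=2$. The bilinear estimate is in the spirit of Duke, Friedlander and Iwaniec \cite{DFI97}.

\subsection{Basic notation}
We write $\TT=\RR/\ZZ$, $e(x)=e^{2\pi\ri x}$, $\bar k=\max(1,|k|)$, and $\|x\|$ for the distance from $x$ to $\ZZ$. For planar vectors, $u\wedge u'$ is their determinant. A power of two may have a negative exponent.

Fix $\sigma>1$. Let $\varepsilon>0$ be a small number, to be chosen at the end in terms of $\sigma$, and let $X$ be sufficiently large in terms of $\sigma$ and $\varepsilon$. Put $T=\log X$, let $\delta$ be the largest power of two not exceeding $\varepsilon T^{-4/3}$, and put $\mu=\delta T^2$. Then
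\begin{align}\label{eq:parameters}
\mu\asymp\varepsilon T^{2/3},\qquad \delta\mu^2\le\varepsilon^3,\qquad \delta T\log(1/\delta)\to0\quad(X\to\infty).
\end{align}
Until $\varepsilon$ is fixed, the constants $C_j$ and those implied by $\ll$, $\asymp$ and $O$ may depend on $\sigma$, but not on $\varepsilon$ or $X$.

\section{Lattice point sets from pairs of lines}\label{sec:lines}

\subsection{Rational lines}
Let $L\cong\ZZ^3$ be the group of affine functions $b(\bsxi)=p_1\xi_1+p_2\xi_2+p_3$ on $\RR^2$ with coefficient vector $\bsp\in\ZZ^3$. Let $\bsone\in L$ be the constant function. We call $b$ a \emph{line} if $\gcd(p_1,p_2)=1$. The group $\Gamma=\SL_2(\ZZ)\ltimes\ZZ^2$ acts on $\RR^2$, and hence on $L$, and it is transitive on lines.

For $b,b'\in L$ put $N(b,b')=\det(b,b',\bsone)=p_1p_2'-p_2p_1'$, and suppose that this number is not zero. In coordinates with respect to the basis $b,b',\bsone$, the group $L$ becomes a lattice $L(b,b')\supseteq\ZZ^3$, in which $\ZZ^3$ has index $|N(b,b')|$. Its dual lattice is
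\begin{align}\label{eq:dual}
\Lambda(b,b')=\{(\bsp\cdot\bsn,\ \bsp'\cdot\bsn,\ n_3)\mid\bsn\in\ZZ^3\}.
\end{align}
Let $d(b,b')$ be the index of $\ZZ b+\ZZ b'$ in $L\cap(\RR b+\RR b')$. A prime $q$ divides $d(b,b')$ exactly when $b$ and $b'$ are linearly dependent modulo $q$. We call the pair \emph{primitive} if $d(b,b')=1$.

A primitive pair extends to a basis of $L$. Hence for every $a\in L$ with $n=\det(b,b',a)\ne0$ there is a unique $\bsv=\bsv(b,b';a)\in(n^{-1}\ZZ/\ZZ)^2$ such that
\begin{align}\label{eq:v}
v_1b+v_2b'+a/n\in L.
\end{align}
We abbreviate $\bsv(b,b')=\bsv(b,b';\bsone)$. With $N=N(b,b')$ and $\bsv=\bsv(b,b')$, the group $L(b,b')/\ZZ^3$ is generated by $(v_1,v_2,1/N)$. It is thus a rank-1 lattice with $|N|$ points, and
\begin{align}\label{eq:dual2}
\Lambda(b,b')=\{\bsk\in\ZZ^3\mid k_1v_1+k_2v_2+k_3/N\in\ZZ\}.
\end{align}
All these objects are unchanged when $\Gamma$ acts on the pair.

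\subsection{Frames and mean values}
A \emph{frame} is a point $(g,\bsxi)$ of $\Gcal=\SL_2(\RR)\times\RR^2$. The group $\Gamma$ acts on $g$ through its linear part, and on $\bsxi$ as before. A frame assigns to $b\in L$ the coordinates
\[ u_b=(p_1,p_2)g\in\RR^2,\qquad w_b=b(\bsxi)\in\RR. \]
These do not change when $\Gamma$ acts on the frame and on $b$ simultaneously, and $u_b\wedge u_{b'}=N(b,b')$. For $\Rcal\subset\RR^2\times\RR$ we write $b\in\Rcal$ if $(u_b,w_b)\in\Rcal$.

We identify $\Gcal/\mathrm{SO}(2)$ with $\Xcal=\HH\times\RR^2$, where $\HH$ is the hyperbolic plane. The point $\tau=\omega+\ri y\in\HH$ is determined by
\begin{align}\label{eq:norm}
|u_b|^2=|p_2\tau-p_1|^2/y .
\end{align}
We equip $\Xcal$ with the measure $y^{-2}\rd\omega\rd y\rd\bsxi$, and $\Gcal$ with the corresponding Haar measure. The space $Y=\Gamma\backslash\Xcal$ has finite volume.

\begin{lemma}\label{lem:mean}
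The following statements hold, where means are taken over $\Gamma\backslash\Gcal$.
\begin{enumerate}
\item For $H>0$ and $0<\beta<1$, the mean number of $b\in L\setminus\{0\}$ with $|u_b|\le H$ and $|w_b|\le\beta$ is $O(H^2\beta)$.
\item Let $\Rcal\subset\RR^2\times\RR$ be a measurable set on which $|u|$ varies by a bounded factor. Suppose that its projection to the $u$-plane has area at most $a$, and that its sections with $u$ fixed have length at most $\beta$. For $S,D\ge1$, the mean number of pairs $b,b'\in\Rcal$ with $0<|N(b,b')|\le S$ and $d(b,b')\ge D$ is $O(a\beta^2SD^{-1/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first statement, average over $\bsxi$ and apply Siegel's mean value formula \cite{Sie45} to $(p_1,p_2)$.

For the second, fix $N\ne0$. The group $\Gamma$ consists of the automorphisms of $L$ of determinant one that fix $\bsone$. So it acts freely on the pairs with $N(b,b')=N$, and an orbit is determined by $L(b,b')$. The integral over $\Gamma\backslash\Gcal$ therefore unfolds to a sum over orbits of integrals over $\Gcal$. For a fixed pair, use $(u,w,u',w')$ with $u\wedge u'=N$ as coordinates on $\Gcal$. Haar measure is then a constant multiple of
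\[ N^{-2}\rd u\rd t\rd w\rd w',\qquad t=u\cdot u'/|u|^2, \]
whatever the orbit. So $\Rcal\times\Rcal$ has measure $O(a\beta^2N^{-2})$.

Consider lattices in which $\ZZ^3$ has index $|N|$, and which meet the plane of the first two coordinates in a lattice of index $d$ over $\ZZ^2$. Here $d$ divides $N$. There are $\sum_{j\mid d}j\ll d^{3/2}$ choices for the planar lattice and $(N/d)^2$ choices for a further generator. Summing over all of them gives
\begin{align}\label{eq:all-lattices}
\sum_{0<|N|\le S}\ \sum_{d\mid N,\ d\ge D}d^{3/2}\frac{N^2}{d^2}\cdot\frac{a\beta^2}{N^2}\ll a\beta^2SD^{-1/2},
\end{align}
as required. \qed
\end{proof}

\subsection{Sums over lines and the spectral gap}
Let $b_0(\bsxi)=\xi_1$, so that $|u_{b_0}|^2=1/y$. The stabilizer $\Gamma_\infty$ of $b_0$ consists of the maps
\[ (\tau,\xi_1,\xi_2)\mapsto(\tau+n,\ \xi_1,\ \xi_2-n\xi_1+n'),\qquad n,n'\in\ZZ. \]
Let $\Psi\ge0$ be a $\Gamma_\infty$-invariant function on $\Xcal$, and let $m(\Psi)$ be its integral over $\Gamma_\infty\backslash\Xcal$. For a line $b=b_0\circ\gamma$ with $\gamma\in\Gamma$, put $\Psi_b=\Psi\circ\gamma$.

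For a prime $q$, let $\Gamma_q$ be the stabilizer of the affine line $\{\xi_1=0\}\subset\FF_q^2$. It has index $q(q+1)$ in $\Gamma$. Put $\Gamma_1=\Gamma$, $Y_q=\Gamma_q\backslash\Xcal$, and let $\kappa_q$ be the volume of $Y_q$. We write $b\sim_qb'$ if the two lines are proportional modulo $q$; for $q=1$ this is no condition. The function $\Pcal_q\Psi=\sum_{b\sim_qb_0}\Psi_b$ lives on $Y_q$, and unfolding gives
\begin{align}\label{eq:unfold}
\int_{Y_q}\Pcal_q\Psi=m(\Psi),\qquad \|\Pcal_q\Psi\|_{L^2(Y_q)}^2=\int_Y\sum_{b\sim_qb'}\Psi_b\Psi_{b'} .
\end{align}

Let $\Acal_t$ be the operator that averages a function on $\Xcal$ over the hyperbolic disc of radius $t$ about $\tau$, with $\bsxi$ fixed. It commutes with $\Gamma$ and with $\Pcal_q$, preserves integrals, and does not increase $L^2$ norms.

\begin{lemma}\label{lem:gap}
There is a function $\theta(t)\le1$, tending to $0$ as $t\to\infty$, such that $\|\Acal_tf\|_2\le\theta(t)\|f\|_2$ whenever $q$ is $1$ or a prime and $f\in L^2(Y_q)$ has mean zero.
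\end{lemma}

\begin{proof}
The group $\Gamma_q$ is the semidirect product of a congruence subgroup $\Gamma'$ of $\SL_2(\ZZ)$ and a lattice of translations. Expand $f$ in a Fourier series in $\bsxi$. The constant term is a function of mean zero on $\Gamma'\backslash\HH$, where the Laplacian has spectrum in $[3/16,\infty)$ by Selberg's theorem \cite{Sel65}. Each $\Gamma'$-orbit of non-zero frequencies contributes a copy of $L^2(U\backslash\HH)$, where the stabilizer $U$ is a cyclic parabolic group. There the spectrum is $[1/4,\infty)$.

On the spectral component with eigenvalue $\lambda$, the operator $\Acal_t$ is multiplication by the mean over the disc of the spherical function $\varphi_\lambda$, see \cite[Chapter~1]{Iwa02}. For $\lambda\ge3/16$ we have $|\varphi_\lambda|\le\varphi_{3/16}\le1$, and $\varphi_{3/16}$ tends to zero at infinity. \qed
\end{proof}

\subsection{A bilinear estimate}
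The next lemma shows that $\bsv(b,b')$ is evenly distributed, even when the two lines carry arbitrary bounded weights. It is proved in Appendix~\ref{app:bilinear}.

\begin{lemma}\label{lem:bilinear}
Let $C\ge1$, $M\ge2$, $H\ge M^{10}$ and $\beta=M/H^2$. Let $\Rcal$ and $\Rcal'$ be convex subsets of $\{H/C\le|u|\le CH,\ |w|\le\beta\}$ with $|u\wedge u'|\ge H^2/C$ on $\Rcal\times\Rcal'$. Let $\Omega\subseteq\Gamma\backslash\Gcal$ be a measurable set of frames for which at most $CM$ elements of $L$ lie in $\Rcal\cup\Rcal'$. Let $f_b$ and $f'_b$ be $\Gamma$-invariant measurable functions of a frame and a line $b$, bounded by $1$ in absolute value, which vanish unless $b\in\Rcal$ and $b\in\Rcal'$, respectively. Then for $\bsl\in\ZZ^2$ with $0<|\bsl|_\infty\le M^{1/100}$,
\[ \int_\Omega\Big|\sum_{(b,b')\ \mathrm{primitive}}f_bf'_{b'}\,e(\bsl\cdot\bsv(b,b'))\Big|\ll_CM^{2-1/600}. \]
\end{lemma}

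\section{Admissible points on a line}\label{sec:admissible}

\subsection{Weights on the torus}\label{subsec:weights}
We first define a weight on $\TT^2$ which penalizes small values of $r(\bsh)\|\bsh\cdot\bsx\|$.

\begin{definition}
A \emph{cell} is a triple $c=(K_1,K_2,V)$, where $K_1,K_2\in\{0,1,2,4,8,\ldots\}$ are not both zero and $V$ is a power of two in $[\delta,1]$. Put
\[ \Delta(c)=V/(\bar K_1\bar K_2),\qquad A_i(c)=K_i/\Delta(c). \]
For $\bsh\in\ZZ^2$ we write $\bsh\in c$ if, for $i=1,2$, either $K_i/2<|h_i|\le K_i$ or $h_i=K_i=0$.
\end{definition}

For $\bsx\in\TT^2$, let $\bsx^c$ be obtained by rounding $x_i$ down to a multiple of $1/A_i(c)$ whenever $K_i\ne0$. Let $n_c(\bsx)$ count the $\bsh\in c$ with $\|\bsh\cdot\bsx^c\|\le5\Delta(c)$. The triangle inequality gives two properties of a vector $\bsh\in c$.
\begin{itemize}
\item[(P1)] If $\|\bsh\cdot\bsx'\|\le\Delta(c)$ for some $\bsx'$ with $A_i(c)\|x_i'-x_i\|\le1$ for $i=1,2$, then $\bsh$ is counted by $n_c(\bsx)$.
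\item[(P2)] If $\bsh$ is counted by $n_c(\bsx)$, then $\|\bsh\cdot\bsx\|\le7\Delta(c)$.
\end{itemize}
For powers of two $A_1,A_2\ge1/2$ we define, with $0^0=1$,
\[ W_{A_1,A_2}(\bsx):=\prod_{\substack{c=(K_1,K_2,V)\\ A_1(c)\le A_1,\ A_2(c)\le A_2}}\big(1-(\delta/V)^\sigma\big)^{n_c(\bsx)},\qquad
E(A_1,A_2):=\int_{\TT^2}W_{A_1,A_2}. \]
The weight takes values in $[0,1]$ and is non-increasing in $A_1$ and $A_2$. As a function of $x_i$, it is constant on dyadic intervals of length $\min(1,1/A_i)$. It vanishes as soon as one of the cells with $V=\delta$ has $n_c(\bsx)>0$. In Appendix~\ref{app:weights} we prove the following.

\begin{lemma}\label{lem:weights}
There is a constant $C_0$ such that, for powers of two $A_1,A_2\in[1/2,X^2]$:
\begin{enumerate}
\item $E(A_1,A_2)\ge\eta:=e^{-C_0\mu}$;
\item $E(2A_1,A_2)\ge(1-O(\delta T))E(A_1,A_2)$;
\item $E(A_1,2A_2)\ge\big(1-O(\delta\log(2A_1^2/A_2))\big)E(A_1,A_2)$ if $A_2\le A_1^2$.
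\end{enumerate}
\end{lemma}

\subsection{Equidistribution of the admissible points}\label{subsec:flat}
Fix a power of two $R\ge8$ with $72\,\theta(\log(2R)+1)\le1/2$. Define $j_1$ by $R^{j_1}\le X<R^{j_1+1}$, and put
\[ j_0=j_1-\lceil30\log_2(1/\eta)\rceil,\quad H^2=R^{j_1},\quad M_0=R^{j_1-j_0},\quad y_*=R^{-j_0},\quad A=y_*^{-2}. \]
Thus
\begin{align}\label{eq:scales}
H^2\asymp X,\qquad y_*=M_0/H^2,\qquad M_0\ge\eta^{-30},\qquad \log M_0\ll\mu=o(T).
\end{align}

We now attach the weight to a thin strip around $b_0$. For $\tau=\omega+\ri y$ let $\omega_*=y_*\lfloor\omega/y_*\rfloor$. Let $B\le M_0^{2000}$ be a power of two with $B\ge1$, let $i\in\ZZ$, and let $j_0\le j\le j_1$. We put
\[ \Psi_j^{B,i}(\tau,\bsxi):=W_{R^j,A/B}\big(\omega,\ \xi_2+\xi_1\omega_*+iB/A\big) \]
if $R^{-j}\le y<2R^{-j}$ and $|\xi_1|\le By_*$, and $\Psi_j^{B,i}(\tau,\bsxi):=0$ otherwise. This function is $\Gamma_\infty$-invariant, and
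\begin{align}\label{eq:mass}
m(\Psi_j^{B,i})=BR^{j-j_0}E(R^j,A/B).
\end{align}

\begin{lemma}\label{lem:flat}
Let $q$ be $1$ or a prime, and let $(j_0+j_1)/2\le j\le j_1$. Then
\[ \|\Pcal_q\Psi_j^{B,i}\|_2\le\big(144\,\kappa_q^{-1/2}+\eta^{10}\big)\,m(\Psi_j^{B,i}). \]
\end{lemma}

\begin{proof}
We omit the superscripts and put $a_j=\|\Pcal_q\Psi_j\|_2/m(\Psi_j)$.

First let $j=j_0$. The lines that occur in \eqref{eq:unfold} have $|u_b|^2\asymp1/y_*$ and $|w_b|\le By_*<1/2$. Two such lines with $N(b,b')=0$ satisfy $b'=\pm b$. Hence Lemma~\ref{lem:mean} gives $\|\Pcal_q\Psi_{j_0}\|_2^2\ll B+B^2$. By \eqref{eq:mass} and Lemma~\ref{lem:weights}, we get $a_{j_0}\ll1/\eta$.

Next suppose that $\Psi_{j+1}(\tau,\bsxi)>0$. Consider the points $\omega'+\ri y'$ such that $R^{-j}\le y'<2R^{-j}$ and $\omega'$ lies in the same dyadic interval of length $R^{-j}$ as $\omega$. They form a set of hyperbolic area $1/2$, and they all have the same value of $\omega_*$. On this set $\Psi_j(\cdot,\bsxi)\ge\Psi_{j+1}(\tau,\bsxi)$. The set lies in the disc of radius $t=\log(2R)+1$ about $\tau$, whose area is less than $18R$. Therefore $\Psi_{j+1}\le36R\,\Acal_t\Psi_j$.

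On the other hand, \eqref{eq:mass} and Lemma~\ref{lem:weights} give
\begin{align}\label{eq:mass-growth}
m(\Psi_{j+1})\ge\frac R2\,m(\Psi_j).
\end{align}
Splitting $\Pcal_q\Psi_j$ into its mean and a function of mean zero, we obtain from Lemma~\ref{lem:gap} that
\[ a_{j+1}\le72\big(\kappa_q^{-1/2}+\theta(t)a_j\big)\le72\,\kappa_q^{-1/2}+a_j/2 . \]
Thus $a_j\le144\,\kappa_q^{-1/2}+2^{j_0-j}a_{j_0}$. In the stated range we have $2^{j_0-j}\le\eta^{15}$, which completes the proof. \qed
\end{proof}

Fix $t_1$ with $144\,\theta(t_1)\le1/100$, and put
\[ F=\Acal_{t_1}\Psi_{j_1}^{1,0},\qquad m=m(F)=M_0E(H^2,A),\qquad Z=m^2/\kappa_1. \]
Then $0\le F\le1$ and $Z\gg\eta^2M_0^2$. If $F_b>0$, then $|u_b|\asymp H$ and $|w_b|\le y_*$. Lemmas~\ref{lem:gap} and \ref{lem:flat} give
\begin{align}\label{eq:flat}
\|\Pcal_qF-m/\kappa_q\|_2\le\big(\kappa_q^{-1/2}/100+\eta^{10}\big)m .
\end{align}

\section{The worst-case error bounds}

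\subsection{Selecting a pair of lines}
The dual vectors with small $k_1$ and $k_2$ will be controlled by a trigonometric polynomial in $\bsv(b,b')$. For $0<\Delta\le1$, let $\Phi_\Delta$ be the Fej\'er kernel of order $\lceil1/(4\Delta)\rceil$, scaled so that $\Phi_\Delta(0)=\pi^2/4$. Then $\Phi_\Delta\ge0$, and $\Phi_\Delta(x)\ge1$ for $\|x\|\le\Delta$. Its degree is at most $1/\Delta$, its mean is $O(\Delta)$, and its Fourier coefficients are non-negative. Define
\[ \Theta(\bsv):=\sum_{\substack{\bsh\in\ZZ^2\\0<|\bsh|_\infty\le M_0}}\ \sum_V(\delta/V)^\sigma\,\Phi_{V/r(\bsh)}(\bsh\cdot\bsv), \]
where $V$ runs over the powers of two in $[\delta,1]$. Since $\sigma>1$, we have by \eqref{eq:parameters} and \eqref{eq:scales}
\begin{align}\label{eq:Theta}
\hat\Theta(\bszero)\ll\delta\log^2M_0\ll\varepsilon^3,\qquad \sum_{\bsl}|\hat\Theta(\bsl)|\ll M_0^2,
\end{align}
and $\hat\Theta(\bsl)=0$ for $|\bsl|_\infty>M_0^4$.

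We also need to compare a point near two lines with their crossing point.

\begin{lemma}\label{lem:crossing}
Let $b'$ be a line with $N=N(b_0,b')$ and $|N|\gg H^2$, and write $b'(\bsxi)=N(\omega'\xi_1+\xi_2-\zeta')$. Suppose that $(\tau,\bsxi)$ satisfies $|u_{b_0}|\asymp|u_{b'}|\asymp H$ and $|w_{b_0}|,|w_{b'}|\le By_*$. Then
\[ |\omega-\omega'|\ll H^{-2},\qquad |\xi_2+\xi_1\omega_*-\zeta'|\ll B/A . \]
\end{lemma}

\begin{proof}
By \eqref{eq:norm} we have $|N|\,|\tau-\omega'|=|u_{b'}|/|u_{b_0}|\ll1$. This gives the first bound, and also $|\omega_*-\omega'|\ll y_*$. The second quantity is at most $|w_{b'}|/|N|+|\xi_1|\,|\omega_*-\omega'|\ll By_*^2$. \qed
\end{proof}

\begin{proposition}\label{prop:pair}
If $\varepsilon$ is small enough, then there are a point of $\Xcal$ and a primitive pair of lines $b,b'$ such that
\[ |N(b,b')|\asymp H^2,\qquad F_b>\eta^3,\qquad F_{b'}>\eta^3,\qquad \Theta(\bsv(b,b'))<1. \]
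\end{proposition}

\begin{proof}
Consider the integral $\int_Y\sum_{b,b'}F_bF_{b'}$. By \eqref{eq:unfold} and the Cauchy--Schwarz inequality, it is at least $Z$. All pairs that contribute satisfy $|N(b,b')|\ll H^2$. We discard five parts of this integral and show that they add up to less than $Z$.

\emph{Small angles.} Let $k\in\NN$ be a constant to be chosen, and put $t=k\log R$. The implied constants in this step do not depend on $k$. Suppose that $F_bF_{b'}>0$ at $(\tau,\bsxi)$ and that $|N(b,b')|\le R^{-k}H^2$.

Let $\tau_b$ be the point at distance $t$ from $\tau$ on the geodesic ray towards the cusp $p_1/p_2$ of $b$. The angle between the rays for $b$ and $b'$ is twice the angle between the directions $\pm u_b$ and $\pm u_{b'}$. It is therefore $O(R^{-k})$, and $\tau_b$ and $\tau_{b'}$ are at bounded distance.

For $b=b_0$ we have $\tau_b=\omega+\ri R^ky$. Choose $\tau_1$ within distance $t_1$ of $\tau$ such that $\Psi^{1,0}_{j_1}(\tau_1,\bsxi)\ge F(\tau,\bsxi)$. As in the proof of Lemma~\ref{lem:flat}, we have $\Psi^{1,0}_{j_1-k}(\cdot,\bsxi)\ge F(\tau,\bsxi)$ on a set of area $1/2$, and this set is at bounded distance from $\tau_b$. Put $U=\Acal_{t_2}\Psi^{1,0}_{j_1-k}$, where $t_2$ is a large constant independent of $k$. Then $F_bF_{b'}(\tau,\bsxi)\ll U_bU_{b'}(\tau',\bsxi)$ for all $\tau'$ in the unit disc about $\tau_b$. Hence
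\[ F_bF_{b'}\ll R^k\Acal_{t+1}(U_bU_{b'}). \]
We sum over the pairs and integrate. By Lemma~\ref{lem:flat} and \eqref{eq:mass-growth}, these pairs contribute
\[ \ll R^k\|\Pcal_1U\|_2^2\ll R^km(\Psi^{1,0}_{j_1-k})^2\ll(4/R)^kZ . \]
We fix $k$ so that the contribution is at most $Z/20$. From now on we consider only pairs with $|N(b,b')|>R^{-k}H^2$, which we call \emph{transversal}.

\emph{Pairs that are not primitive.} By Lemma~\ref{lem:mean}, pairs with $d(b,b')\ge\eta^{-6}$ contribute $O(M_0^2\eta^3)=O(\eta Z)$. Any other pair that is not primitive satisfies $b\sim_qb'$ for a prime $q\le\eta^{-6}$. By \eqref{eq:unfold} and \eqref{eq:flat}, these contribute at most
\[ \sum_{q\le\eta^{-6}}\big(1.01\,\kappa_q^{-1/2}+\eta^{10}\big)^2m^2\le\Big(1.03\sum_q\frac1{q(q+1)}+O(\eta^4)\Big)Z\le\frac Z2, \]
since the sum over all primes is less than $1/6+1/12+1/5=0.45$.

\emph{Small weights.} By Lemma~\ref{lem:mean}, the part where $F_bF_{b'}\le\eta^3$ contributes $O(\eta^3M_0^2)=O(\eta Z)$. Elsewhere both factors exceed $\eta^3$, because $F\le1$.

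\emph{Crowded points.} From now on let $B=M_0^{2000}$ and $M=BM_0=H^2By_*$. Let $C_1$ be a constant specified in the next step. Let $Y'\subseteq Y$ be the set where at most $C_2M$ elements $a\in L$ satisfy $|u_a|\le C_1H$ and $|w_a|\le C_1By_*$. By Lemma~\ref{lem:mean} and Markov's inequality, we can choose $C_2$ so that $Y\setminus Y'$ has volume at most $\kappa_1/100$. By \eqref{eq:flat}, this set contributes at most
\[ 2(m/\kappa_1)^2\kappa_1/100+2\|\Pcal_1F-m/\kappa_1\|_2^2\le Z/20 . \]

\emph{Large values of $\Theta$.} It remains to bound
\[ \Sigma=\int_{Y'}\ \sum_{\substack{(b,b')\ \text{primitive}\\ \text{and transversal}}}F_bF_{b'}\,\Theta(\bsv(b,b')). \]
We first pass to strips that are $B$ times wider. Put $G=\sum_{|i|\le C_3}\Acal_{t_1}\Psi_{j_1}^{B,i}$, where $C_3$ is a large constant. Take a transversal pair with $F_bF_{b'}>0$ at $(\tau,\bsxi)$, and any $\bsxi'$ with $|b(\bsxi')|,|b'(\bsxi')|\le By_*$. We claim that
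\begin{align}\label{eq:widen}
F_b(\tau,\bsxi)\le G_b(\tau,\bsxi'),\qquad F_{b'}(\tau,\bsxi)\le G_{b'}(\tau,\bsxi').
\end{align}
It suffices to prove the first inequality for $b=b_0$. Let $\tau_1$ be within distance $t_1$ of $\tau$. By Lemma~\ref{lem:crossing} at $\tau_1$, the numbers $\xi_2+\xi_1\omega_*$ and $\xi_2'+\xi_1'\omega_*$ differ by $O(B/A)$. We have $W_{H^2,A}\le W_{H^2,A/B}$, and the latter is constant on dyadic intervals of length $B/A$ in the second variable. Hence $\Psi^{1,0}_{j_1}(\tau_1,\bsxi)\le\Psi^{B,i}_{j_1}(\tau_1,\bsxi')$ for some $|i|\le C_3$. Averaging over $\tau_1$ gives \eqref{eq:widen}.

Let $C_4$ be such that $G_b>0$ implies $|u_b|\le C_4H$. By transversality, every $a\in L$ with $|u_a|\le C_4H$ is the sum of a constant and a combination of $b$ and $b'$ with bounded coefficients. So $|a(\bsxi)-a(\bsxi')|\ll By_*$. Let $Y''$ be the set where at most $C_2M$ elements of $L$ satisfy $|u_a|\le C_4H$ and $|w_a|\le By_*$. If $C_1$ is large enough, then $(\tau,\bsxi)\in Y'$ implies $(\tau,\bsxi')\in Y''$.

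For fixed $\tau,b,b'$, the points $\bsxi'$ fill a parallelogram whose area is $B^2$ times that of the parallelogram $|b|,|b'|\le y_*$ containing $\bsxi$. Unfolding over the orbits of pairs, we obtain
\[ \Sigma\le B^{-2}\int_{Y''}\ \sum_{\substack{(b,b')\ \text{primitive}\\ \text{and transversal}}}G_bG_{b'}\,\Theta(\bsv(b,b')). \]

Lift this integral to $\Gamma\backslash\Gcal$, and divide the directions of $u$ into a bounded number of short arcs. Keep the pairs of arcs in which a transversal pair with $G_bG_{b'}>0$ can occur. Since $\Theta\ge0$, we may extend the sum to all primitive pairs in these arcs. If the arcs are short enough, Lemma~\ref{lem:bilinear} applies to the convex hulls of the corresponding regions, with $\beta=By_*$. Its conditions $H\ge M^{10}$ and $|\bsl|_\infty\le M^{1/100}$ hold by \eqref{eq:scales} and the bound on the degree of $\Theta$. Expanding $\Theta$ in its Fourier series and using \eqref{eq:Theta}, we get
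\[ \Sigma\ll B^{-2}\big(\varepsilon^3\|\Pcal_1G\|_2^2+M_0^2M^{2-1/600}\big). \]
The second term contributes at most $M_0^4M^{-1/600}\le M_0\ll\eta Z$. For the first, Lemma~\ref{lem:flat} and \eqref{eq:mass} give $\|\Pcal_1G\|_2\ll BM_0E(H^2,A/B)$. Applying the third part of Lemma~\ref{lem:weights} exactly $\log_2B$ times, we find
\[ \frac{E(H^2,A)}{E(H^2,A/B)}\ge1-O\big(\delta\log B\,\log(2BM_0^2)\big)\ge1-O(\varepsilon^3)\ge\frac12 \]
for small $\varepsilon$. Hence $\Sigma\ll(\varepsilon^3+\eta)Z$, and this bounds the contribution of the remaining pairs with $\Theta\ge1$.

The five parts add up to at most $(3/5+O(\varepsilon^3+\eta))Z$. This is less than $Z$ if $\varepsilon$ is small and $X$ is large. \qed
\end{proof}

\subsection{The Zaremba index and the dual lattice sum}\label{subsec:main}
The large dual vectors are controlled by the small ones through a standard counting argument.

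\begin{lemma}\label{lem:tail}
Let $\Lambda\subseteq\ZZ^3$ be a lattice and $K=2^p$ with $p\in\NN$. Then
\[ \sum_{\bszero\ne\bsk\in\Lambda}r(\bsk)^{-\sigma}\ll K^{-\sigma}p^2+\sum_{\bszero\ne\bsk\in\Lambda,\ r(\bsk)\le K}r(\bsk)^{-\sigma}. \]
\end{lemma}

\begin{proof}
For $\bst\in\ZZ_{\ge0}^3$ put $|\bst|=t_1+t_2+t_3$, and let $n(\bst)$ count the $\bsk\in\Lambda$ with $|k_j|\le2^{t_j}$ for all $j$. If $\bst\ge\bst'$ componentwise, then cutting the box into pieces with sides $2^{t_j'}$ and taking differences gives $n(\bst)\ll2^{|\bst|-|\bst'|}n(\bst')$. Hence
\[ \sum_{r(\bsk)>K}r(\bsk)^{-\sigma}\ll\sum_{|\bst|>p}2^{-\sigma|\bst|}n(\bst)\ll K^{-\sigma}\sum_{|\bst'|=p}n(\bst')\sum_{j\ge1}j^22^{-(\sigma-1)j}. \]
In the sum over $\bst'$, the zero vector is counted $O(p^2)$ times. A non-zero vector is counted only if $r(\bsk)\le K$, and then $O(\log^2(2K/r(\bsk)))=O((K/r(\bsk))^\sigma)$ times. \qed
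\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
For every $\sigma>1$ there are constants $c,C>0$ with the following property. For every sufficiently large $X$ there are an integer $N\in[cX,X]$ and a vector $\bsz\in\{1,\ldots,N-1\}^3$ such that
\[ \rho(N,\bsz)\ge\frac{cN}{(\log N)^{4/3}}\qquad\text{and}\qquad S_\sigma(N,\bsz)\le C\,\frac{(\log N)^{(4\sigma+2)/3}}{N^\sigma}. \]
\end{theorem}

\begin{proof}
Fix $\varepsilon$, and take the point $(\tau,\bsxi)$ and the pair $b,b'$ from Proposition~\ref{prop:pair}. Put $N=|N(b,b')|$ and $\Lambda=\Lambda(b,b')$. Let $C_5\ge4$ be a large constant, and call $\bsk\in\Lambda\setminus\{\bszero\}$ \emph{small} if $r(\bsk)\le N/C_5$. For such a vector, let $V_{\bsk}$ be the least power of two that is at least $\max(\delta,C_5r(\bsk)/N)$. Thus $\delta\le V_{\bsk}\le1$. We show that
\begin{align}\label{eq:claim}
V_{\bsk}>\delta\ \text{ for all small }\bsk,\qquad \sum_{\bsk\ \text{small}}(\delta/V_{\bsk})^\sigma\ll\mu .
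\end{align}

First consider small vectors with $|k_1|,|k_2|\le M_0$. Put $\bsh=(k_1,k_2)$ and $\bsv=\bsv(b,b')$. By \eqref{eq:dual2} and $|k_3|<N/2$, the vector $\bsh$ is non-zero and determines $\bsk$. Moreover,
\[ \|\bsh\cdot\bsv\|=|k_3|/N\le V_{\bsk}/r(\bsh). \]
The sum of $(\delta/V_{\bsk})^\sigma$ over these vectors is therefore at most $\Theta(\bsv)<1$. In particular, $V_{\bsk}>\delta$ for each of them.

Next consider small vectors with $|k_1|\le|k_2|$ and $|k_2|>M_0$. We may assume that $b=b_0$. Since $F_b>\eta^3$, there is a point $\tau_1$ within distance $t_1$ of $\tau$ with $\Psi^{1,0}_{j_1}(\tau_1,\bsxi)>\eta^3$. Write $\bsx'=(\omega',\zeta')$ in the notation of Lemma~\ref{lem:crossing}. That lemma, with $B=1$, gives a point $\bsx$ such that
\[ W_{H^2,A}(\bsx)>\eta^3,\qquad |x_1-x_1'|\le C_6/H^2,\qquad |x_2-x_2'|\le C_6/A, \]
where $C_6\ge1$ does not depend on $C_5$. Put $\bsh=(k_1,-k_3)$. By \eqref{eq:dual} we have $k_2/N(b,b')\equiv\bsh\cdot\bsx'\pmod1$. Since $0<|k_2|<N/2$, the vector $\bsh$ is non-zero and determines $\bsk$.

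Let $c$ be the cell that contains $\bsh$ and has $V=V_{\bsk}$. Then $\Delta(c)\ge C_5|k_2|/(4N)$, so $\|\bsh\cdot\bsx'\|\le\Delta(c)$. Using $|k_3|\le N/|k_2|$ and $A=H^4/M_0^2$, we obtain for large $C_5$
\[ A_1(c)\le\frac{8N|k_1|}{C_5|k_2|}\le\frac{H^2}{C_6},\qquad
A_2(c)\le\frac{8N|k_3|}{C_5|k_2|}\le\frac{8N^2}{C_5M_0^2}\le\frac A{C_6}. \]
So $c$ occurs in $W_{H^2,A}$, and $\bsh$ is counted by $n_c(\bsx)$ because of (P1). Taking the product over the vectors under consideration gives
\[ \eta^3<W_{H^2,A}(\bsx)\le\prod_{\bsk}\big(1-(\delta/V_{\bsk})^\sigma\big). \]
Hence $V_{\bsk}>\delta$ for each of them, and $\sum_{\bsk}(\delta/V_{\bsk})^\sigma\le3C_0\mu$. Interchanging $b$ and $b'$ treats the remaining small vectors. This proves \eqref{eq:claim}.

The inequality $V_{\bsk}>\delta$ implies $r(\bsk)>\delta N/C_5$ and $V_{\bsk}<2C_5r(\bsk)/N$. So $r(\bsk)\gg\delta N$ on $\Lambda\setminus\{\bszero\}$. By \eqref{eq:claim} and Lemma~\ref{lem:tail},
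\[ \sum_{\bszero\ne\bsk\in\Lambda}r(\bsk)^{-\sigma}\ll N^{-\sigma}\big(T^2+\delta^{-\sigma}\mu\big)\ll N^{-\sigma}T^{(4\sigma+2)/3}. \]
By \eqref{eq:dual2} we have $\Lambda=P^\perp_{N,\bsz}$ for some $\bsz$. No component of $\bsz$ vanishes modulo $N$, since $\Lambda$ contains no unit vector. Finally $N\asymp X$, and replacing $X$ by a constant multiple gives $N\le X$. \qed
\end{proof}

\begin{remark}\label{rem:universal}
For $\sigma'\ge\sigma$ we have $S_{\sigma'}\le\rho^{\sigma-\sigma'}S_\sigma$. Hence the same $N$ and $\bsz$ satisfy the second bound of Theorem~\ref{thm:main} for every exponent $\sigma'\ge\sigma$, with a constant depending on $\sigma$ and $\sigma'$.
\end{remark}

\begin{remark}
The exponent $4/3$ comes from the condition $\delta\mu^2\le\varepsilon^3$. The admissible points have total weight $e^{-O(\mu)}$, so we need $M_0=e^{O(\mu)}$ lines through a typical point before two admissible ones meet. The dual vectors with $|k_1|,|k_2|\le M_0$ are then treated only by a first moment, which costs $\delta\log^2M_0$. Lemmas~\ref{lem:weights} and \ref{lem:flat} need only that $\delta T\log(1/\delta)$ be small, which is within a factor $\log\log N$ of the conjectured range.
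\end{remark}

\subsection{Korobov and non-periodic Sobolev spaces}\label{subsec:errors}
We use the spaces of \cite{GSY19}, with fixed non-negative weights $\bsgamma$. The space $\Hcal(K^{\rsob}_{2,\bsgamma,3})$ is the Sobolev space of dominating mixed smoothness $2$ on $[0,1]^3$, without boundary conditions. The space $\Hcal(K^{\rsobodda}_{\alpha,\bsgamma,3})$ is the subspace of the Sobolev space of order $\alpha$ in which, in each variable, the derivatives of odd order at most $\alpha-2$ agree at the two endpoints.

Let $P^\phi_{N,\bsz}$ be the image of $P_{N,\bsz}$ under the tent map $\phi(x)=1-|2x-1|$, applied in each coordinate. Let $P^{\rsym}_{N,\bsz}$ be the multiset union of its eight images under the reflections $x_j\mapsto1-x_j$. Theorems~2 and 3 of \cite{GSY19} give, for every $N$ and $\bsz$ and for even $\alpha$,
\begin{align}\label{eq:GSY}
\begin{split}
e^{\wor}(P^\phi_{N,\bsz};\Hcal(K^{\rsob}_{2,\bsgamma,3}))&\ll_{\bsgamma}S_2(N,\bsz),\\
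e^{\wor}(P^{\rsym}_{N,\bsz};\Hcal(K^{\rsobodda}_{\alpha,\bsgamma,3}))&\ll_{\alpha,\bsgamma}S_\alpha(N,\bsz).
\end{split}
\end{align}

\begin{corollary}
Let $1/2<\alpha_0\le1$. For every sufficiently large $X$ there are $N\asymp X$ and $\bsz\in\{1,\ldots,N-1\}^3$ for which the following bounds hold simultaneously:
\begin{align*}
e^{\wor}(P_{N,\bsz};\Hcal(K^{\rkor}_{\alpha,\bsgamma,3}))&\ll N^{-\alpha}(\log N)^{(4\alpha+1)/3}&&\text{for all }\alpha\ge\alpha_0,\\
e^{\wor}(P^\phi_{N,\bsz};\Hcal(K^{\rsob}_{2,\bsgamma,3}))&\ll N^{-2}(\log N)^{10/3},\\
e^{\wor}(P^{\rsym}_{N,\bsz};\Hcal(K^{\rsobodda}_{\alpha,\bsgamma,3}))&\ll N^{-\alpha}(\log N)^{(4\alpha+2)/3}&&\text{for all even }\alpha\ge2.
\end{align*}
The implied constants depend only on $\alpha_0$, $\alpha$ and $\bsgamma$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} with $\sigma=2\alpha_0$, together with Remark~\ref{rem:universal}. The first bound follows because the squared worst-case error in the Korobov space is $O(S_{2\alpha})$. The other two follow from \eqref{eq:GSY}. \qed
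\end{proof}

\begin{remark}
Bakhvalov's bound gives the exponents $2\alpha$, $4$ and $2\alpha$ in these three cases. Our proof shows existence only. We do not know whether a component-by-component search finds such generating vectors.
\end{remark}

\appendix

\section{Proof of Lemma~\ref{lem:weights}}\label{app:weights}
Call a cell \emph{new} if $A_1(c)=2A_1$ and $A_2(c)\le A_2$. Let $n^*$ be the largest number of new cells with a common value of $V$. We prove that
\begin{align}\label{eq:increment}
E(2A_1,A_2)\ge(1-C_7\delta n^*)E(A_1,A_2).
\end{align}
By symmetry, the same then holds with the two indices interchanged.

This implies the lemma. A new cell is determined by $V$ and $K_2\le A_2$, so $n^*\ll T$. This gives the second statement. The first follows from $E(1/2,1/2)=1$ in $O(T)$ steps. For the third, the relevant cells have $A_2(c)=2A_2$ and $A_1(c)\le A_1$, and they are determined by $V$ and $K_1$. If $K_1\ne0$, then
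\[ K_1^3\le K_1^3/V=A_1(c)^2/A_2(c)\le A_1^2/A_2. \]
So there are $O(\log(2A_1^2/A_2))$ of them for each $V$.

We prove \eqref{eq:increment} by induction on $A_1$, with $A_2$ fixed. Put $D=\delta^{-11}$. Let $A_1'=A_1/D$ if $A_1\ge D$, and $A_1'=1/2$ otherwise, and write $W'=W_{A_1',A_2}$. By the induction hypothesis and \eqref{eq:parameters},
\[ \int W'\le\big(1-O(\delta T\log D)\big)^{-1}E(A_1,A_2)\le2E(A_1,A_2). \]
Since $W_{A_1,A_2}\le W'$, we have
\[ E(A_1,A_2)-E(2A_1,A_2)\le\sum_{c\ \text{new}}(\delta/V)^\sigma\int n_cW' . \]
As $\sum_V(\delta/V)^\sigma V\ll\delta$, it suffices to prove that
\begin{align}\label{eq:conditional}
\int n_cW'\ll V\int W'
\end{align}
for each new cell $c=(K_1,K_2,V)$, with an absolute constant. Note that $K_1\ne0$, and write $\Delta=\Delta(c)$.

If $A_1<D$, then $W'$ does not depend on $x_1$. Integrating over $x_1$ and using (P2) gives \eqref{eq:conditional}, since $c$ contains $O(K_1\bar K_2)$ vectors.

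Now let $A_1\ge D$. Fix $x_2$ and a dyadic interval $J$ of length $D/A_1$ on which the constant value of $W'(\cdot,x_2)$ is positive. Fix $x_1\in J$, and note that $K_1|J|=2D\Delta$. Consider the lattice and the box
\begin{align*}
&\{(\bsh\cdot\bsx-n,\ h_1,\ h_2)\mid\bsh\in\ZZ^2,\ n\in\ZZ\},\\
&\Ccal=[-3D\Delta,3D\Delta]\times[-K_1,K_1]\times[-\bar K_2,\bar K_2].
\end{align*}
The lattice has covolume $1$, and the box has volume $24DV$. For $\bsh\in c$ and $n\in\ZZ$, the set of $x_1'\in J$ with $|h_1x_1'+h_2x_2-n|\le7\Delta$ has length at most $28\Delta/K_1=14|J|/D$. It is empty unless the corresponding lattice point lies in $\Ccal$. By (P2), it is therefore enough to show that $\Ccal$ contains $O(DV)$ lattice points.

Let $\lambda_1\le\lambda_2\le\lambda_3$ be the successive minima of $\Ccal$. The number of lattice points is $O(\prod_j\max(1,1/\lambda_j))$, see \cite{BHW93}, and $\lambda_1\lambda_2\lambda_3\asymp1/(DV)$ by Minkowski's second theorem. As $DV\ge\delta^{-10}$, it remains to prove that
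\begin{align}\label{eq:minima}
\lambda_1\gg\delta^6,\qquad \lambda_1\lambda_2\gg1/(DV).
\end{align}

Let $\lambda\le1/2$ be a power of two, and suppose that $\lambda\Ccal$ contains a lattice point with $\bsh\ne\bszero$. Let $c'=(K_1',K_2',\delta)$ be the cell containing $\bsh$. Then $K_i'\le\lambda K_i$. The ratio $\varpi=\bar K_1'\bar K_2'/(K_1\bar K_2)$ is at most $\lambda$, and at most $\lambda^2$ if $h_1h_2\ne0$. Moreover, $\Delta(c')\ge\delta\Delta/\varpi$.

Assume that $\lambda\varpi\le\delta/(4D)$. Then $\Delta(c')\ge4\lambda D\Delta$, and so $A_i(c')\le A_i(c)/(4D)$. Thus $c'$ occurs in $W'$. We also have $\|\bsh\cdot\bsx\|\le\Delta(c')$, so (P1) gives $W'(\bsx)=0$, a contradiction. Hence $\lambda\varpi>\delta^{12}/4$. This shows that $\lambda\gg\delta^6$, and that $\lambda\gg\delta^4$ if $h_1h_2\ne0$.

A non-zero lattice point with $\bsh=\bszero$ lies in $\lambda\Ccal$ only if $3\lambda D\Delta\ge1$. We have $D\Delta\le D/K_1$ and $D\Delta=K_1|J|/2\le K_1$, so $D\Delta\le D^{1/2}$. Again $\lambda\gg\delta^6$. This proves the first bound of \eqref{eq:minima}.

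If $\lambda_2$ is at least a small constant times $\delta^4$, then $\lambda_1\lambda_2\gg\delta^{10}\ge1/(DV)$. Otherwise the two vectors that realize $\lambda_1$ and $\lambda_2$, and also their sum, satisfy $h_1h_2=0$. They then both lie in the plane $h_1=0$ or both in the plane $h_2=0$. The lattice meets each of these planes in a lattice of covolume $1$. Hence
\[ 1\le6\lambda_1\lambda_2D\Delta\max(K_1,\bar K_2)\le6\lambda_1\lambda_2DV. \]
This proves \eqref{eq:minima}, and with it the lemma. \qed

\section{Proof of Lemma~\ref{lem:bilinear}}\label{app:bilinear}
Implied constants may depend on $C$. Interchanging the two lines replaces $\bsv$ by $-(v_2,v_1)$, so we may assume that $\ell_1\ne0$. Put $\nu=M^{1/100}$. Let $\chi(b,b')=e(\bsl\cdot\bsv(b,b'))$ if the pair is primitive, and $\chi(b,b')=0$ otherwise.

\paragraph{The Cauchy--Schwarz inequality.}
Cut $\Rcal$ into $O(\nu^2)$ pieces $\Qcal$, on each of which $\arg u$ varies by at most $1/\nu$ and $w/|u|$ by at most $\beta/(\nu H)$. By the Cauchy--Schwarz inequality in the frame and in $b'$, the square of the contribution of $\Qcal$ is
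\[ \ll M\int_\Omega\ \sum_{\text{lines }b,\tilde b\in\Qcal}|U(b,\tilde b)|,\qquad
U(b,\tilde b)=\sum_{b'\in L,\ b'\in\Rcal'}\chi(b,b')\overline{\chi(\tilde b,b')}. \]
The lemma follows once we show that
\begin{align}\label{eq:goal}
\int_\Omega\ \sum_{b,\tilde b\in\Qcal}|U(b,\tilde b)|\ll M^3\nu^{-4-1/3},
\end{align}
since the total is then $O(M^2\nu^{-1/6})$.

Put $N_0=N(b,\tilde b)$ and $d=d(b,\tilde b)$. We always have $|N_0|\ll H^2/\nu$, and $|U|\ll M$ on $\Omega$. If $N_0=0$, then $\tilde b=b$, and these terms contribute $O(M^2)$. By Lemma~\ref{lem:mean}, the mean number of pairs in $\Qcal$ with $0<|N_0|\le S$ and $d\ge D$ is $O(H^2\beta^2\nu^{-3}SD^{-1/2})$. So the pairs with $|N_0|\le H^2\nu^{-4/3}$, and those with $d>\nu$, contribute an amount that is admissible in \eqref{eq:goal}.

For the other pairs we drop the restriction to $\Omega$ and unfold as in Lemma~\ref{lem:mean}. Fix $N_0$, and fix the coordinates $(u,w)$ and $(\tilde u,\tilde w)$ of the pair. We work in the basis $b=\bse_1$, $\tilde b=\bse_2$, $\bsone=\bse_3$. Then $\Rcal'$ becomes a convex set $\Dcal$ which does not depend on the orbit. The group $L$ becomes a member of the family $\Fcal$ of lattices $L'\supseteq\ZZ^3$ such that $\ZZ^3$ has index $|N_0|$, the vector $\bse_1$ is primitive in $L'$, and $d\le\nu$.

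We shall define $U^*(L')$ for all $L'\in\Fcal$ so that $U=U^*+O(M\nu^{-1/3})$, and prove that
\begin{align}\label{eq:goal2}
\sum_{L'\in\Fcal}|U^*(L')|\ll|\Fcal|\,M\nu^{-1/3}.
\end{align}
The sum \eqref{eq:all-lattices} counts all lattices in $\Fcal$, and it is $O(M^2\nu^{-4})$ here. So \eqref{eq:goal2} implies \eqref{eq:goal}.

\paragraph{Slices and rows.}
For $b'=\bst\in L'$ put $n=\det(b,b',\tilde b)=-N_0t_3$, which is a multiple of $d$. We call the set of $b'\in L'$ with a given $n$ a \emph{slice}, and a coset of $\ZZ b$ a \emph{row}.

The vector $\tilde b-(|\tilde u|/|u|)b$ has coordinates of size $O(H/\nu)$ and $O(\beta/\nu)$. Hence $|n|\ll M/\nu$ on $\Dcal$. Also $|t_2|=|u\wedge u_{b'}|/|N_0|\ll\nu^{4/3}$ on $\Dcal$, and every line parallel to $\bse_1$ meets $\Dcal$ in an interval of length $O(1)$. The slice $n=0$ has a basis $b,a$, where the second coordinate of $a$ is $1/d$. So in each slice, at most
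\[ Q\ll d\nu^{4/3}\le\nu^{7/3} \]
rows lie on lines that meet $\Dcal$, and each of them has $O(1)$ points in $\Dcal$.

We discard the $n$ with $|n|\le M^{1/2}$, and those whose powerful part exceeds $M^{1/8}$. There are $O(M^{15/16})$ of them, so they contribute $O(M^{15/16}\nu^{7/3})=O(M\nu^{-1/3})$ to $U$.

Let $n$ be one of the remaining values, and let $(b,b')$ be primitive. Write $\bsv(b,b';\tilde b)=(a_1,a_2)/n$, so that
\begin{align}\label{eq:relation}
a_1b+a_2b'+\tilde b\equiv0\pmod{nL'}.
\end{align}
The pair $(\tilde b,b')$ is primitive exactly when $a_1$ is a unit modulo $n$. In that case $\bsv(\tilde b,b';b)=-(a_1^{-1},a_1^{-1}a_2)/n$, with inverses taken modulo $n$.

Write $\tilde b=y_1b+y_2b'+y_3\bsone$. For $b'\in\Rcal'$, the hypothesis on $u\wedge u'$ gives $|y_1|,|y_2|\ll1$. By \eqref{eq:v},
\[ \bsv(b,b')=\bsv(b,b';\tilde b)+(y_1,y_2)/n . \]
The same applies with $b$ and $\tilde b$ interchanged. Hence $\chi(b,b')\overline{\chi(\tilde b,b')}=\psi(b')+O(\nu M^{-1/2})$, where
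\begin{align}\label{eq:psi}
\psi(b')=e\Big(\frac{\ell_1a_1+\ell_2a_2+(\ell_1+\ell_2a_2)a_1^{-1}}n\Big)
\end{align}
if both pairs are primitive, and $\psi(b')=0$ otherwise. We define $U^*(L')$ as the sum of $\psi$ over the points of $\Dcal$ in the remaining slices. There are $O(M\nu^{1/3})$ such points, so indeed $U=U^*+O(M\nu^{-1/3})$.

\paragraph{Averaging over shears.}
For $j\in\ZZ$, the shear $\bst\mapsto\bst+jt_3\bse_1$ preserves $\ZZ^3$ and fixes $b$ and $\tilde b$. It therefore permutes $\Fcal$ and preserves $d$, $n$ and $\psi$. Consequently the left side of \eqref{eq:goal2} is at most
\[ \sum_{L'\in\Fcal}\ \sum_n\frac1{|N_0|}\sum_{j=1}^{|N_0|}|U_{n,j}|,\qquad
U_{n,j}=\sum_{\substack{\bst\ \text{in slice}\ n\\ \bst+jt_3\bse_1\in\Dcal}}\psi(\bst). \]
We claim that
\begin{align}\label{eq:mean-square}
\frac1{|N_0|}\sum_{j=1}^{|N_0|}|U_{n,j}|^2\ll Q+Q^2M^{-1/7}.
\end{align}
Since there are $O(M/(\nu d))$ values of $n$, this gives \eqref{eq:goal2}, because
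\[ \frac M{\nu d}\big(d^{1/2}\nu^{2/3}+d\nu^{4/3}M^{-1/14}\big)\ll M\nu^{-1/3}. \]

To prove \eqref{eq:mean-square}, expand the square. For $\bst,\bst'$ in the slice, let $J(\bst,\bst')$ be the interval of real $x$ for which both $\bst+x\bse_1$ and $\bst'+x\bse_1$ lie in $\Dcal$. Its length is $O(1)$. Modulo simultaneous translation by $\ZZ\bse_1$, there are $O(Q^2)$ pairs for which it is non-empty, and $O(Q)$ of them lie in a single row.

Replacing $b'$ by $b'+kb$ in \eqref{eq:relation} replaces $(a_1,a_2)$ by $(a_1-ka_2,a_2)$. In particular, $\psi$ has period $n\bse_1$. The numbers $jt_3$, $j\in\ZZ$, form a progression with spacing $|n/N_0|$. So the left side of \eqref{eq:mean-square} equals
\[ \sum_{(\bst,\bst')\bmod\ZZ\bse_1}|J(\bst,\bst')|\cdot\frac1{|n|}\sum_{k\bmod n}\psi(\bst+k\bse_1)\overline{\psi(\bst'+k\bse_1)}+O\Big(\frac{Q^2|n|}{|N_0|}\Big). \]
The error term is $O(Q^2/M)$, since $H\ge M^{10}$. Pairs in a single row contribute $O(Q)$.

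\paragraph{Complete sums.}
Let $\bst$ and $\bst'$ lie in different rows. Then $\bst-\bst'\in k'a+\ZZ b$ with $0<|k'|\ll\nu^{7/3}$. We may assume that both points form primitive pairs with $b$, as the sum over $k$ vanishes otherwise. Let $(a_1,a_2)$ and $(a_1',a_2')$ be their coefficients in \eqref{eq:relation}.

Let $n_1$ be the product of the primes $q$ that divide $n$ exactly once and do not divide $\ell_1dk'$. Then
\[ n_1\gg M^{1/2-1/8}\nu^{-13/3}\ge M^{0.33}. \]
Let $q$ divide $n_1$. We have $q\nmid a_2a_2'$, since otherwise \eqref{eq:relation} would make $b$ and $\tilde b$ dependent modulo $q$. We also have $a_2\not\equiv a_2'\pmod q$. Otherwise \eqref{eq:relation} would make $\bst-\bst'$ a multiple of $b$ modulo $q$, whereas $b$ and $a$ are independent modulo $q$ and $q\nmid k'$.

By the Chinese remainder theorem, the sum over $k$ is a product of sums to prime power moduli. By \eqref{eq:psi}, the phase of the factor at $q$ is a rational function of $k$ over $\FF_q$. It has at most two finite poles, which are simple, and its linear term is a unit times $\ell_1(a_2'-a_2)k\ne0$.

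We use Weil's bound in the following form \cite{MM91}: if a rational function $f$ over $\FF_q$ has exactly $j\ge1$ poles on the projective line, all of them simple, then $|\sum_ke(f(k)/q)|\le2j\sqrt q$, where the sum omits the poles. Our sum omits at most two further points, so the factor at $q$ is at most $8\sqrt q$ in absolute value. Estimating the other factors trivially, we get
\[ \frac1{|n|}\Big|\sum_{k\bmod n}\psi(\bst+k\bse_1)\overline{\psi(\bst'+k\bse_1)}\Big|\le\prod_{q\mid n_1}\frac8{\sqrt q}\ll M^{-1/7}. \]
This proves \eqref{eq:mean-square} and completes the proof of the lemma. \qed

\end{document}
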